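\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\newtheorem{rmk}[para]{\bf Remark}
\theoremstyle{plain}
\newtheorem{thm}[para]{\bf Theorem}
\newtheorem{lemma}[para]{\bf Lemma}
\newtheorem{cor}[para]{\bf Corollary}
\newtheorem{prop}[para]{\bf Proposition}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frh}{{\mathfrak h}}
\newcommand{\frl}{{\mathfrak l}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frq}{{\mathfrak q}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oP}{\overline{P}}
\newcommand{\on}{\overline{\frn}}
\newcommand{\op}{\overline{\frp}}
\newcommand{\hU}{\widehat{U}}
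\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\sub}{\subset}

\begin{document}

\title[On the admissibility of Jacquet modules]{On the admissibility of Jacquet modules of locally analytic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\Qp$ and let $P=LN$ be a parabolic subgroup. We prove that the naive Jacquet functor, given by Hausdorff $N$-coinvariants, sends admissible locally analytic representations of $G$ to admissible representations of $L$. The same holds for admissible Banach representations, unitary or not. We derive consequences for adjunction, for multiplicities, and for embeddings of irreducible representations into parabolic inductions.
\end{abstract}

\maketitle

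\tableofcontents

\section{Introduction}

The starting point of this paper is Orlik's study \cite{O} of the functors $\cF^G_P$ of Orlik and Strauch \cite{OS}. For a parabolic subgroup $P=LN$ of a $p$-adic reductive group $G$, his main tools are the naive Jacquet functor
$$V\longmapsto V_N=V/\overline{\langle nv-v \mid n\in N,\ v\in V\rangle}$$
and a version of the Casselman--Jacquet functor. He evaluates them by passing to the dual $V'$ and to its Banach completions. There the invariant vectors lie in a completed highest weight module, and they can be located by their weights. This method goes back to \cite{OSch,Br}. In these papers it is applied to representations of the form $\cF^G_P(M,\pi)$.

\vskip8pt
Here we apply it to arbitrary admissible representations. The functor $V\mapsto V_N$ is left adjoint to parabolic induction. For smooth representations it preserves admissibility, by a basic theorem of Jacquet \cite[\S 3.3]{Ca1}. The proof averages over compact open subgroups of $N$. This is impossible for locally analytic representations, because there is no locally analytic Haar distribution. To our knowledge it has remained open whether Jacquet's theorem holds for the admissible representations of Schneider and Teitelbaum \cite{ST2}. We prove that it does.

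\vskip8pt
{\bf Theorem 1.} {\it Let $V$ be an admissible locally analytic representation of $G$. Then $V_N$ is an admissible locally analytic representation of $L$.}
\vskip8pt

There is no condition on $p$, on $G$ or on $P$, and $V$ need not have finite length or an infinitesimal character. The module $V_N$ had been determined for special families: for principal series and Orlik--Strauch representations \cite{Ko,OSch,Br,O}, and for the locally analytic vectors of irreducible admissible unitary representations of ${\rm GL}_2(\Qp)$ \cite{Do}. The general finiteness theorem of Emerton \cite{Em1} concerns a different functor $J_P$, which is built from invariants and whose values are in general only essentially admissible. For smooth representations in characteristic $p$ the analogue of Theorem 1 is due to Abe, Henniart and Vign\'eras \cite{AHV}.

\vskip8pt
We obtain a more precise statement. Let $H=\oN_0L_0N_0$ be a small uniform open subgroup of $G$ as in Section \ref{setup}, and let $D_n(H)$, $n\geq 1$, be the usual Banach completions of its distribution algebra $D(H)$.

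\vskip8pt
{\bf Theorem 2.} {\it For $V$ as above and all $n\geq 1$, the natural map
$$D_n(L_0)\otimes_{D(L_0)}(V_N)'\longrightarrow D_n(H)\otimes_{D(H)}V'$$
is injective.}
\vskip8pt

For smooth $V$ this is the dual of Jacquet's lemma. To prove Theorems 1 and 2 we consider the closed submodule of $V'$ generated by $(V_N)'$ and filter it by the action of the opposite unipotent radical $\oN$, in the manner of Casselman \cite{Ca2}. The quotients of this filtration are coadmissible over $D(L_0)$. They do not change when $\oN_0$ is contracted by a central element of $L$, and this replaces the averaging. We may therefore compute them with the Lie algebra of $\oN$. A weight argument then shows that, at each radius, $(V_N)'$ injects into one of them.

\vskip8pt
The same construction applies to Banach representations.

\vskip8pt
{\bf Theorem 3.} {\it Let $\Pi$ be an admissible Banach representation of $G$. Then $\Pi_N$ is an admissible Banach representation of $L$.}
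\vskip8pt

For unitary $\Pi$ this can be deduced from \cite{AHV} by reduction modulo $p$. That argument is not available in general, for instance for non-unitary principal series.

\vskip8pt
Finally, call a representation {\it cuspidal} if its Jacquet modules for all proper parabolic subgroups vanish.

\vskip8pt
{\bf Theorem 4.} {\it Every topologically irreducible admissible locally analytic representation $V$ of $G$ embeds into $\Ind^G_P(\sigma)$, for some parabolic subgroup $P=LN$ and some admissible cuspidal representation $\sigma$ of $L$. One can take $\sigma$ topologically irreducible if $L$ is a torus or if $V$ has finite length at every radius.}
\vskip8pt

The last condition is defined in Section \ref{subrep}. We do not know whether it can be dropped, nor whether $V\mapsto V_N$ preserves finite length.

\vskip8pt
{\it Notation and conventions.} Let $F\sub K$ be finite extensions of $\Qp$, let ${\bf G}$ be a connected reductive group over $F$, and put $G={\bf G}(F)$. Representations are on $K$-vector spaces, and $V'$ is the strong dual of $V$. Gothic letters denote Lie algebras. Enveloping algebras $U(\frg)$, their centres $Z(\frg)$ and distribution algebras $D(H)$ have coefficients in $K$. Parabolic induction is not normalized.

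For a compact locally $F$-analytic group, the $F$-analytic distribution algebra is the quotient of the $\Qp$-analytic one by a closed two-sided ideal. So a locally $F$-analytic representation is admissible if and only if it is admissible as a locally $\Qp$-analytic representation \cite[3.7, 3.8, proof of 5.1]{ST2}. We may therefore replace ${\bf G}$ by its Weil restriction, and {\it we assume from now on that $F=\Qp$}.

\section{A review of distribution algebras and coadmissible modules}

\subsection{The algebras \texorpdfstring{$D_n(H)$}{Dn(H)}}

We refer to \cite[\S\S 2--4]{ST2} for the following material, and to \cite[\S 2]{DPS} for the normalization used here.

Put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $H$ be a uniform pro-$p$ group. Then $H=\exp(q\cL)$ for a $\Zp$-Lie lattice $\cL\sub\frh$. For a basis $x_1,\dots,x_d$ of $q\cL$ put
$$b^\alpha=(\exp x_1-1)^{\alpha_1}\cdots(\exp x_d-1)^{\alpha_d},\qquad \alpha\in{\mathbb Z}_{\geq 0}^d .$$
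For $n\geq 1$, the Banach algebra $D_n(H)$ consists of the series $\sum c_\alpha b^\alpha$ with $|c_\alpha|\,q^{-|\alpha|/p^n}\to 0$. It does not depend on the basis, and $D(H)=\varprojlim_n D_n(H)$ is a Fr\'echet--Stein presentation. The elements of $H$ span a dense subspace of $D(H)$ and of $D_n(H)$. Hence a closed $H$-stable subspace of a topological module over one of these algebras is a submodule.

Let $\hU_n(\frh)$ be the $p$-adic completion of the enveloping algebra of $p^n\cL$, tensored with $K$. It is a closed subalgebra of $D_n(H)$, and
$$D_n(H)=\bigoplus_{g\in H/H^{p^n}}\hU_n(\frh)\,g .$$
An element $\exp(x)$ of $H^{p^n}$ equals $\sum_k x^k/k!\in \hU_n(\frh)$.

A $D(H)$-module $X$ is {\it coadmissible} if $X=\varprojlim_n X_n$ for finitely generated $D_n(H)$-modules $X_n$ with $D_n(H)\otimes_{D_{n+1}(H)}X_{n+1}=X_n$. It carries the projective limit topology. A locally analytic representation of $G$ on a space of compact type is {\it admissible} if its dual is a coadmissible $D(H)$-module, with this topology, for one (equivalently every) open uniform subgroup $H$.

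\begin{thm}\label{review}
a) {\rm \cite[\S\S 2, 4]{ST2}} The Banach algebras $D_n(H)$ and $\hU_n(\frh)$ are Noetherian. A finitely generated module over one of them has a unique topology making it a Banach module. All its submodules are closed, and all linear maps from it to Banach modules are continuous.

\vskip4pt
b) {\rm \cite[\S 3]{ST2}} If $X$ is coadmissible, then $X_n=D_n(H)\otimes_{D(H)}X$, and $X\to X_n$ has dense image. The functor $X\mapsto X_n$ is exact. Linear maps between coadmissible modules are continuous and have closed image. If $Y\sub X$ is a closed submodule, then $Y$ and $X/Y$ are coadmissible, with the induced topologies, and $Y_n$ is the closure of the image of $Y$ in $X_n$.

\vskip4pt
c) {\rm (Quillen's lemma, \cite[Theorem D and \S 8]{AW})} Every endomorphism of a simple $\hU_n(\frh)$-module, $n\geq 1$, is algebraic over $K$.
\end{thm}

\begin{lemma}\label{hopf}
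An endomorphism with dense image of a coadmissible module $X$ is a topological automorphism.
\end{lemma}

\begin{proof}
It is surjective, so it induces a surjective endomorphism of each Noetherian module $X_n$. Such an endomorphism is bijective.
\end{proof}

\subsection{Restriction to a subgroup}

Suppose that $\cL=\cL'\oplus\cL''$ as $\Zp$-modules, where $\cL'$ and $\cL''$ are Lie sublattices. Put $H'=\exp(q\cL')$ and $H''=\exp(q\cL'')$. Using a basis of $q\cL'$ followed by a basis of $q\cL''$, we get $H=H'H''$ and $D_n(H)=D_n(H')\,\hat\otimes_K\, D_n(H'')$.

\begin{lemma}\label{restriction}
Let $J\sub D(H'')$ be a closed left ideal containing all but finitely many of the monomials $b^\alpha$ of $H''$. Let $X$ be a coadmissible $D(H)$-module in which the vectors killed by $J$ generate a dense submodule. Then $X$ is coadmissible over $D(H')$, with the same topology, and
$$D_n(H')\otimes_{D(H')}X=D_n(H)\otimes_{D(H)}X .$$
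\end{lemma}

\begin{proof}
Let $\overline J$ be the closure of $J$ in $D_n(H'')$. The space $T=D(H'')/J$ is finite-dimensional and equal to $D_n(H'')/\overline J$. The left ideal $D_n(H)J$ is closed, so it equals $D_n(H')\hat\otimes_K\overline J$. Thus
$$Q_n:=D_n(H)/D_n(H)J=D_n(H')\otimes_K T$$
as a $D_n(H')$-module. In particular, $Q_n$ is the base change of $Q_{n+1}$ for the algebras of $H$ and also for those of $H'$.

By Theorem \ref{review} a), the module $X_{n+1}$ is generated by finitely many vectors killed by $J$. Write $X_{n+1}=Q_{n+1}^s/R$. It is finitely generated over $D_{n+1}(H')$, and
$$X_n=Q_n^s/D_n(H)R,\qquad D_n(H')\otimes_{D_{n+1}(H')}X_{n+1}=Q_n^s/D_n(H')R .$$
Both $D_n(H)R$ and $D_n(H')R$ are closed in $Q_n^s$. Both contain the image of $R$ as a dense subspace, because $R$ is a $D_{n+1}(H)$-module and the maps $D_{n+1}\to D_n$ have dense image. So they coincide, and the $X_n$ also define a coadmissible $D(H')$-module.
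\end{proof}

\section{Jacquet functors}

\subsection{The Jacquet module and its dual}\label{setup}

Fix a parabolic subgroup $P=LN$, with opposite $\oP=L\oN$. Choose a cocharacter $\nu$ of the centre of ${\bf L}$ whose weight spaces $\frg_i$ satisfy
$$\on=\bigoplus_{i<0}\frg_i,\qquad \frl=\frg_0,\qquad \frn=\bigoplus_{i>0}\frg_i .$$
Put $h=d\nu(1)\in\frl$ and $z=\nu(p)^{-1}\in L$. Then ${\rm ad}(h)$ acts on $\frg_i$ by $i$, and ${\rm Ad}(z)$ acts by $p^{-i}$.

Choose a Lie lattice $\cL=\bigoplus_i(\cL\cap\frg_i)$ so small that $H=\exp(q\cL)$ is an open uniform subgroup of $G$. The intersections of $\cL$ with $\on,\frl,\frn,\op$ define uniform subgroups $\oN_0,L_0,N_0,\oP_0$. We have $H=\oP_0N_0$ and $\oP_0=\oN_0L_0=L_0\oN_0$. For $a\geq 0$ put
$$\oN_a=z^a\,\oN_0\,z^{-a}.$$
These groups decrease with $a$. They are normalized by $L_0$, and $\oN_a\sub H^{p^a}$.

\vskip8pt
Let $V$ be an admissible locally analytic representation of $G$. We write
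$$\cV=V',\qquad \cV_n=D_n(H)\otimes_{D(H)}\cV,\qquad E=H^0(N,\cV).$$
The quotient $V_N$ is a locally analytic $L$-representation of compact type. Its strong dual is $E$ with the subspace topology \cite[1.2]{ST1}, cf.\ \cite[\S 3.1]{O}. So Theorem 1 says that $E$ is a coadmissible $D(L_0)$-module.

\vskip8pt
Let $\cU^j\sub U(\on)$ be the finite-dimensional subspace on which ${\rm ad}(h)$ acts by $-j$. We use the notations $\cU^{<j}$ and $\cU^{\geq j}$ for the corresponding sums. The next lemma is a standard use of the centre, as in \cite{CO}.

\begin{lemma}\label{polynomials}
There are monic polynomials $\Phi,R\in Z(\frg)[t]$ with the following properties.

a) If a vector $e$ in a $U(\frg)$-module is killed by $\frn$, and $u\in\cU^j$, then $\Phi(h+j)ue=0$.

b) For each $j$, the element $R(j)$ lies in the ideal of $Z(\frg)[t]$ generated by $\Phi(t)$ and $\Phi(t+j)$.
\end{lemma}

\begin{proof}
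The Harish-Chandra map $\gamma:Z(\frg)\to Z(\frl)$ satisfies $c-\gamma(c)\in U(\frg)\frn$, and $Z(\frl)$ is finite over its image. Since $h\in Z(\frl)$, there is a monic $\Phi$ with $\Phi(h)\in U(\frg)\frn$. Now a) follows from $\Phi(h+j)u=u\Phi(h)$. For b), let $R(y)$ be the resultant of $\Phi(t)$ and $\Phi(t+y)$ with respect to $t$. In terms of the formal roots $\lambda_i$ of $\Phi$ it is $\prod_{i,k}(y+\lambda_i-\lambda_k)$, so it is monic.
\end{proof}

\subsection{Highest weight modules over \texorpdfstring{$\hU_n(\frg)$}{Un(g)}}\label{hw}

Fix $n\geq 1$ and put $A=\hU_n(\frl)$. By the Poincar\'e--Birkhoff--Witt theorem,
$$\hU_n(\frg)=\hU_n(\op)\oplus\hU_n(\frg)\frn,\qquad
\hU_n(\op)=\widehat{\bigoplus}_{j\geq 0}B^j,\qquad B^j=\cU^jA=A\,\cU^j .$$
Here $\widehat\bigoplus$ denotes the space of null sequences. The sum $B=\bigoplus_jB^j$ is a dense graded subring of $\hU_n(\op)$.

By a {\it highest weight module} we mean a finitely generated $\hU_n(\frg)$-module $M$ which is generated by $H^0(\frn,M)$. For such a module let $\Fil^jM$ be the closure of $\cU^{\geq j}M$. It is stable under $Z(\frg)$ and $\hU_n(\op)$.

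Choose generators $e_1,\dots,e_s\in H^0(\frn,M)$. They give a surjection $\hU_n(\op)^s\to M$. The image of $\widehat\bigoplus_{i\geq j}(B^i)^s$ is a $\hU_n(\op)$-submodule, hence closed, so it equals $\Fil^jM$. Therefore
$$\gr M=\bigoplus_j\gr^jM,\qquad \gr^jM=\Fil^jM/\Fil^{j+1}M,$$
is a graded quotient of $B^s$. Moreover $\gr^jM$ is spanned by the image of $\cU^jE_0$, where $E_0=\sum_iAe_i\sub H^0(\frn,M)$.

The first lemma adapts the weight space argument of F\'eaux de Lacroix \cite[1.3]{F}, which also underlies \cite[\S 3.1]{O}, to generalized eigenspaces.

\begin{lemma}\label{weights}
Let $M$ be a highest weight module. Suppose that $\phi(h)$ kills $H^0(\frn,M)$ for some non-zero $\phi\in K[t]$. Then $\bigcap_j\Fil^jM=0$.
\end{lemma}

\begin{proof}
After a finite extension of $K$ we may assume that $\phi$ splits. Let $\lambda_1,\dots,\lambda_r$ be its distinct roots and $d$ its degree. Write $E_0=\bigoplus_iE_{0,i}$ for the decomposition into generalized eigenspaces of $h$. Multiplication gives a continuous surjection
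$$\rho:\widetilde M=\widehat{\bigoplus}_{j,i}\ \cU^j\otimes_KE_{0,i}\longrightarrow M .$$
It is $h$-equivariant if $h$ acts on the summand $(j,i)$ by $\lambda_i-j+\theta$, where $\theta$ is the nilpotent part of $h$ on $E_0$. The operator $\theta$ is bounded on $\widetilde M$, and $\theta^d=0$.

The set $\Omega=\bigcup_i(\lambda_i+\Zp)\sub K$ is compact. For $\Sigma\sub\Omega$ let $\pi_\Sigma$ be the projection of $\widetilde M$ onto the summands with $\lambda_i-j\in\Sigma$. Suppose first that $\Sigma$ is open and closed in $\Omega$. Polynomials are dense in $C(\Omega,K)$ \cite{Ka}, so there is $f\in K[t]$ with $|f-1_\Sigma|\leq|p|$ on $\Omega$. Then $f^{p^k}\to 1_\Sigma$ uniformly on $\Omega$.

For $m\geq 1$, the $m$-th derivative of $f^{p^k}$ is $p^k$ times an integral polynomial in $f,f',\dots,f^{(m)}$, of degree at most $m$ in $f',\dots,f^{(m)}$. Since $|f|\leq 1$ on $\Omega$, this derivative tends to $0$ uniformly on $\Omega$. On the summand $(j,i)$ we have
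$$f^{p^k}(h)=\sum_{m<d}\frac{1}{m!}\,(f^{p^k})^{(m)}(\lambda_i-j)\,\theta^m .$$
Hence $f^{p^k}(h)\to\pi_\Sigma$ in operator norm, and $\pi_\Sigma$ preserves $\ker\rho$.

Now let $\Sigma$ shrink to a point $\mu\in\Omega$. Then $\pi_\Sigma x\to\pi_{\{\mu\}}x$ for every $x\in\widetilde M$, because $x$ is a null sequence. So $\pi_{\{\mu\}}$ preserves $\ker\rho$ too, and it induces a continuous operator on $M$. Every $x\in M$ is the sum of its projections $\pi_{\{\mu\}}x$. Each $\pi_{\{\mu\}}$ kills $\Fil^jM$ for large $j$, since $\lambda_i-j=\mu$ has finitely many solutions. The lemma follows.
\end{proof}

\begin{prop}\label{separated}
For every highest weight module $M$ we have $\bigcap_j\Fil^jM=0$.
\end{prop}

\begin{proof}
Suppose that $x\neq 0$ lies in the intersection. Divide $M$ by a submodule which is maximal among those not containing $x$. We may then assume that every non-zero submodule contains $x$. The submodule $S$ generated by $x$ is simple.

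Let $c\in Z(\frg)$. By Theorem \ref{review} c), some non-zero polynomial $c'$ in $c$ kills $S$. As $M$ is Noetherian, the kernel and the image of $(c')^k$ on $M$ have zero intersection for large $k$. The kernel contains $x$, so the image is zero. Thus every element of the finitely generated commutative algebra $Z(\frg)$ acts algebraically on $M$, and $Z(\frg)$ acts through a finite-dimensional quotient.

Since the monic polynomial $\Phi(h)$ kills $H^0(\frn,M)$, so does $\phi(h)$ for some non-zero $\phi\in K[t]$. Lemma \ref{weights} gives $x=0$, a contradiction.
\end{proof}

\begin{prop}\label{bounded}
Let $M$ be a highest weight module. Then
$$H^0(\frn,M)\cap\Fil^jM=0\qquad\mbox{for all large } j.$$
\end{prop}

\begin{proof}
We first check that $\gr M$ satisfies the ascending chain condition on graded $B$-submodules. It suffices to do this for $B^s$. If $\bigoplus_jY^j\sub B^s$ is a graded submodule, then $Y^j$ is an $A$-submodule of the finitely generated $A$-module $(B^j)^s$, and so it is closed. The closure $\widehat\bigoplus_jY^j$ therefore determines the $Y^j$. It is a submodule of the Noetherian module $\hU_n(\op)^s$, which gives the chain condition.

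The Noetherian ring $Z(\frg)$ acts on $\gr M$ by $B$-linear maps of degree zero. Let $X$ be a non-zero quotient of $\gr M$ by a $Z(\frg)$-stable graded submodule. Let $\frq$ be maximal among the annihilators in $Z(\frg)$ of non-zero homogeneous elements of $X$. Then $\frq$ is prime. The elements killed by $\frq$ form a non-zero $Z(\frg)$-stable graded submodule, on which every $c\notin\frq$ acts injectively. We divide by this submodule and repeat. By the chain condition the process stops. So there are primes $\frq_1,\dots,\frq_r$ such that every $c\notin\bigcup_i\frq_i$ acts injectively on $\gr M$.

The monic polynomial $R$ has only finitely many roots in each domain $Z(\frg)/\frq_i$, and these domains have characteristic zero. Hence there is $j_0$ such that $R(j)$ is injective on $\gr M$ for all $j\geq j_0$.

Let $j\geq j_0$ and $e\in H^0(\frn,M)\cap\Fil^jM$. By Lemma \ref{polynomials} a), the element $\Phi(h)$ kills $e$, and $\Phi(h+j)$ kills $\gr^jM$. By part b), $R(j)$ kills the class of $e$ in $\gr^jM$. Thus $e\in\Fil^{j+1}M$. By induction $e$ lies in every step of the filtration, and $e=0$ by Proposition \ref{separated}.
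\end{proof}

\subsection{An analogue of the Casselman--Jacquet completion}\label{CJ}

We return to $\cV$ and $E$. The algebra $U(\on)/\cU^{\geq j}$ is finite-dimensional, and $\exp(x)\mapsto\sum_kx^k/k!$ is an algebraic homomorphism from $\oN$ to its group of units. For each $a\geq 0$ it extends to a continuous algebra homomorphism
$$\epsilon_j:D(\oN_a)\longrightarrow U(\on)/\cU^{\geq j},$$
which is the natural projection on $U(\on)$. Let $I^j_a$ be its kernel. This is a closed two-sided ideal, stable under conjugation by $L_0$, and
$$D(\oN_a)=\cU^{<j}\oplus I_a^j,\qquad I^j_{a+1}\sub I^j_a,\qquad zI_a^jz^{-1}=I^j_{a+1}.$$
The ideal $I_0^j$ contains the monomials $b^\alpha$ of $\oN_0$ with $|\alpha|\geq j$.

Define closed subspaces of $\cV$, and their quotient, by
$$Y_a=\overline{D(\oN_a)E},\qquad \Fil^jY_a=\overline{I_a^jE},\qquad C_a^j=Y_a/\Fil^jY_a .$$
Both subspaces are stable under $\oN_aL_0$. The ideal $I_a^j$ kills $C_a^j$, and $\cU^{<j}E$ has dense image in $C^j_a$.

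\begin{lemma}\label{coadmissible}
a) The space $Y_0$ is a coadmissible module over $D(H)$ and over $D(\oP_0)$. The two resulting Banach modules $(Y_0)_n$ agree.

b) The space $C_0^j$ is a coadmissible module over $D(\oP_0)$ and over $D(L_0)$. The two resulting Banach modules $(C_0^j)_n$ agree.
\end{lemma}

\begin{proof}
Since $H=\oN_0L_0N_0$ and $E$ is $P$-stable, $Y_0$ is the closed span of $HE$. So it is a closed $D(H)$-submodule of $\cV$. The augmentation ideal of $D(N_0)$ kills $E$. Now a) follows from Lemma \ref{restriction} for $H=\oP_0N_0$.

By a), the quotient $C_0^j$ is coadmissible over $D(\oP_0)$. Then b) follows from Lemma \ref{restriction} for $\oP_0=L_0\oN_0$ and $J=I_0^j$.
\end{proof}

The next statement is the only place in the proof of Theorem 1 where elements of $G$ outside $H$ are used.

\begin{prop}\label{contraction}
For all $a\geq 0$, the inclusion $Y_a\sub Y_0$ induces a topological isomorphism of $D(L_0)$-modules $C_a^j\to C_0^j$.
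\end{prop}

\begin{proof}
Call this map $\iota$. Its image is dense, because it contains the image of $\cU^{<j}E$. The element $z$ is central in $L$ and satisfies $zE=E$. So $z^a$ induces a topological isomorphism of $D(L_0)$-modules $C_0^j\to C_a^j$. The composite $\iota\circ z^a$ is an endomorphism with dense image of the coadmissible module $C_0^j$. By Lemma \ref{hopf} it is a topological automorphism.
\end{proof}

\section{Is the Jacquet module admissible?}\setcounter{subsection}{1}

We keep the notation of the previous section. Let $E_n$ be the closure of the image of $E$ in $\cV_n$. It is a $D_n(L_0)$-submodule, and it is contained in $(Y_0)_n$. The projection $Y_0\to C_0^j$ therefore induces a continuous $D_n(L_0)$-linear map
$$\beta_n^j:E_n\sub (Y_0)_n\longrightarrow (C_0^j)_n .$$

\begin{prop}\label{injective}
For each $n\geq 1$, the map $\beta_n^j$ is injective for all large $j$.
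\end{prop}

\begin{proof}
We proceed in three steps.

\vskip4pt
1) Let $M$ be the closure of the image of $U(\frg)E$ in $\cV_n$. It is a submodule of the finitely generated $\hU_n(\frg)$-module $\cV_n$, and it is generated by the image of $E$. So it is a highest weight module, and $E_n\sub H^0(\frn,M)$. By Proposition \ref{bounded}, the projection
$${\rm pr}:E_n\longrightarrow M/\Fil^jM$$
is injective for large $j$. The spaces $M$ and $\Fil^jM$ are closed and $L_0$-stable, so $M/\Fil^jM$ is a Banach $D_n(L_0)$-module.

\vskip4pt
2) Take $a=n$, so that $\oN_a\sub H^{p^n}$. The map $D(\oN_a)\to D_n(H)$ sends $\exp(x)$ to $\sum_kx^k/k!$. It therefore lands in $\hU_n(\on)=\widehat\bigoplus_i\cU^i$. Its composite with the projection onto $U(\on)/\cU^{\geq j}$ equals $\epsilon_j$, since both maps are continuous and agree on $\oN_a$. So $I_a^j$ is sent into the closure of $\cU^{\geq j}$.

It follows that $\cV\to\cV_n$ maps $Y_a$ into $M$ and $\Fil^jY_a$ into $\Fil^jM$. With Proposition \ref{contraction} we obtain a continuous $D(L_0)$-linear map
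$$C_0^j\ \cong\ C_a^j\longrightarrow M/\Fil^jM .$$
By Lemma \ref{coadmissible} b) it extends to a continuous $D_n(L_0)$-linear map
$$\alpha:(C_0^j)_n\longrightarrow M/\Fil^jM .$$

\vskip4pt
3) The space $E$ is contained in $Y_a$, and the isomorphism $C_a^j\cong C_0^j$ is induced by the inclusion. Hence $\alpha\circ\beta_n^j={\rm pr}$ on the image of $E$, and by continuity on all of $E_n$. As ${\rm pr}$ is injective for large $j$, so is $\beta_n^j$.
\end{proof}

The following theorem contains Theorems 1 and 2.

\begin{thm}\label{main}
Let $V$ be an admissible locally analytic representation of $G$. Then $E=(V_N)'$ is a coadmissible $D(L_0)$-module, and
$$D_n(L_0)\otimes_{D(L_0)}E=E_n\sub\cV_n\qquad\mbox{for all }n\geq 1 .$$
In particular $V_N$ is an admissible representation of $L$.
\end{thm}

\begin{proof}
Let $E^j$ be the closure of the image of $E$ in $C_0^j$. It is a coadmissible $D(L_0)$-module, and $(E^j)_n$ is the closure of the image of $E$ in $(C_0^j)_n$. The image of $\beta_n^j$ is a $D_n(L_0)$-submodule of a finitely generated module, so it is closed. It contains the image of $E$ as a dense subspace, and hence it equals $(E^j)_n$.

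Given $n$, choose $j$ so large that $\beta_n^j$ and $\beta_{n+1}^j$ are both injective. We get isomorphisms of Banach modules $E_n\cong(E^j)_n$ and $E_{n+1}\cong(E^j)_{n+1}$. They are compatible with the transition maps, as one checks on the image of $E$. Thus $E_n$ is finitely generated over $D_n(L_0)$, and
$$D_n(L_0)\otimes_{D_{n+1}(L_0)}E_{n+1}=E_n .$$
Finally, $E$ is closed in $\cV=\varprojlim_n\cV_n$. So $E=\varprojlim_nE_n$ as a topological module.
\end{proof}

\begin{rmk}
If $V$ is smooth, then $\cV_n$ is the dual of the space of $H^{p^n}$-invariants of $V$. The theorem then says that this space surjects onto the $L_0^{p^n}$-invariants of $V_N$, which is Jacquet's lemma.
\end{rmk}

\section{Applications}

\subsection{Adjunction}

For a locally analytic representation $\sigma$ of $L$ of compact type, Frobenius reciprocity \cite[4.2.6]{F} gives
$$\Hom_G(V,\Ind^G_P(\sigma))=\Hom_L(V_N,\sigma).$$
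Parabolic induction preserves admissibility \cite[\S 2.1]{Em2}. So Theorem \ref{main} has the following consequence.

\begin{cor}
The functor $\Ind^G_P$, from admissible locally analytic representations of $L$ to those of $G$, has a left adjoint, namely $V\mapsto V_N$. \qed
\end{cor}

\begin{cor}
Let $V$ be admissible. Then $\Hom_G(V,\Ind^G_P(\sigma))$ is finite-dimensional for every finite-dimensional locally analytic representation $\sigma$ of $L$. Among the characters $\sigma$ with a given restriction to $L_0$, only finitely many give a non-zero space.
\end{cor}

\begin{proof}
The space in question is $\Hom_L(\sigma',E)$. Let $J\sub D(L_0)$ be the annihilator of $\sigma'$. The subspace of $E$ killed by $J$ is a closed submodule. It is thus coadmissible over the finite-dimensional algebra $D(L_0)/J$ \cite[3.7, 3.8]{ST2}, and so it is finite-dimensional. This proves both claims, since $J$ depends only on $\sigma|_{L_0}$.
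\end{proof}

We can also allow coefficients on which $N$ acts non-trivially.

\begin{cor}
Let $V$ be admissible and let $W$ be a finite-dimensional algebraic representation of ${\bf P}_K$. Then $(V\otimes_KW)_N$ is an admissible representation of $L$.
\end{cor}

\begin{proof}
After a twist by a power of an ample line bundle, the homogeneous vector bundle on ${\bf G}/{\bf P}$ attached to $W$ is generated by its global sections. Hence there are an algebraic character $\chi$ of ${\bf L}$, a finite-dimensional algebraic representation $W_1$ of ${\bf G}_K$, and a $P$-equivariant surjection $W_1\to W\otimes\chi$. Tensoring with a finite-dimensional locally analytic representation preserves admissibility \cite[\S 6.1]{Em3}. So $(V\otimes W_1)_N$ is admissible by Theorem \ref{main}. The same then holds for its Hausdorff quotient $(V\otimes W)_N\otimes\chi$, and for $(V\otimes W)_N$.
\end{proof}

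For $W=U(\frn)/\frn^kU(\frn)$, the dual of $(V\otimes W)_N$ is the subspace of $H^0(\frn^k,V')$ on which the action of $N$ is the exponential of that of $\frn$. The spaces $H^0(\frn^k,V')$ are the layers of the Casselman--Jacquet functor of \cite[\S 3.2]{O}.

\subsection{Banach representations}

Let $\Lambda(H)=K\otimes_{\Zp}\Zp[[H]]$. It consists of the series $\sum c_\alpha b^\alpha$ with bounded coefficients. A Banach representation $\Pi$ of $G$ is admissible if $\Pi'$ is finitely generated over $\Lambda(H)$ \cite{ST3}.

We use the following facts. The maps $\Lambda(H)\to D_n(H)$ are flat, and $\Lambda(H)\to D(H)$ is faithfully flat \cite[4.7, 4.11]{ST2}. If $\Pi$ is admissible, then its locally analytic vectors form an admissible representation with dual $D(H)\otimes_{\Lambda(H)}\Pi'$ \cite[7.1]{ST2}. The ring $\Lambda=\Lambda(H)$ is Noetherian and Auslander regular \cite{Ve}. Put
$${\rm grade}(X)=\min\{i\mid\Ext^i_\Lambda(X,\Lambda)\neq 0\}$$
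for a finitely generated $\Lambda$-module $X\neq 0$. Submodules and quotients of $X$ have grade at least ${\rm grade}(X)$. In any descending chain of submodules of $X$, almost all successive quotients are zero or have grade greater than ${\rm grade}(X)$ \cite[\S 4]{Le}, \cite[\S 3.1]{DPS}.

\begin{lemma}\label{finitelevel}
Let $X$ be a finitely generated $\Lambda$-module. Then the map $X\to X_n:=D_n(H)\otimes_\Lambda X$ is injective for all large $n$.
\end{lemma}

\begin{proof}
By flatness the assertion passes to extensions. As $X$ is Noetherian, it suffices to find in each $X\neq 0$ a non-zero submodule for which it holds.

Choose a non-zero submodule of maximal grade $g$. All its non-zero submodules have grade $g$. By the chain property it contains a submodule $Y\neq 0$ all of whose proper non-zero quotients have grade greater than $g$. By flatness and faithful flatness,
$$\Ext^g_{D_n(H)}(Y_n,D_n(H))=\Ext^g_\Lambda(Y,\Lambda)\otimes_\Lambda D_n(H)\neq 0$$
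for large $n$. Let $Y'$ be the kernel of $Y\to Y_n$, so that $Y_n=(Y/Y')_n$. If $Y'\neq 0$, then $\Ext^g_\Lambda(Y/Y',\Lambda)=0$. The left-hand side above then vanishes by flatness, which is a contradiction.
\end{proof}

\begin{thm}
If $\Pi$ is an admissible Banach representation of $G$, then $\Pi_N$ is an admissible Banach representation of $L$.
\end{thm}

\begin{proof}
We must show that $E^b=H^0(N,\Pi')$ is finitely generated over $\Lambda(L_0)$. Let $V$ be the space of locally analytic vectors of $\Pi$. By Lemma \ref{finitelevel} there is $n$ such that $\Pi'$ injects into $\cV_n$. Restriction of functionals identifies $E^b$ with a subspace of $E$. By Proposition \ref{injective}, the $\Lambda(L_0)$-linear map $E^b\to C_0^j$ is injective for large $j$. Fix such a $j$.

Let $e_1,\dots,e_s\in E^b$ generate the $\Lambda(H)$-module $\Lambda(H)E^b$. Order the basis of $q\cL$ according to $H=L_0\oN_0N_0$. Every $\lambda\in\Lambda(H)$ is then a sum
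$$\lambda=\sum_{\beta,\gamma}\lambda_{\beta\gamma}\,\overline b{}^{\,\beta}\,b^\gamma,\qquad\lambda_{\beta\gamma}\in\Lambda(L_0),$$
convergent in $D(H)$, where $\overline b{}^{\,\beta}$ and $b^\gamma$ are the monomials of $\oN_0$ and $N_0$. We have $b^\gamma e_i=0$ for $\gamma\neq 0$, and $\overline b{}^{\,\beta}e_i\in\Fil^jY_0$ for $|\beta|\geq j$. So the image of $E^b$ in $C_0^j$ lies in the $\Lambda(L_0)$-module generated by the finitely many elements $\overline b{}^{\,\beta}e_i$ with $|\beta|<j$. Since $\Lambda(L_0)$ is Noetherian, $E^b$ is finitely generated.
\end{proof}

\subsection{A subrepresentation theorem}\label{subrep}

We say that an admissible representation $V$ has {\it finite length at every radius} if $D_n(H)\otimes_{D(H)}V'$ has finite length over $\hU_n(\frg)$, for all open uniform subgroups $H$ and all $n\geq 1$.

\begin{thm}
Let $V$ be a topologically irreducible admissible locally analytic representation of $G$. Let $P=LN$ be minimal among the parabolic subgroups with $V_N\neq 0$, where $P=G$ is allowed.

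a) The representation $V_N$ is admissible and cuspidal, and $V$ embeds into $\Ind^G_P(V_N)$.

b) Suppose that ${\bf L}$ is a torus or that $V$ has finite length at every radius. Then $V$ embeds into $\Ind^G_P(\sigma)$ for a topologically irreducible admissible cuspidal quotient $\sigma$ of $V_N$.
\end{thm}

\begin{proof}
a) A proper parabolic subgroup of $L$ has the form $P_1\cap L$ with $P_1=L_1N_1\subsetneq P$. We have $H^0(N_1\cap L,E)=H^0(N_1,\cV)=0$, so $V_N$ is cuspidal. It is admissible by Theorem \ref{main}. Frobenius reciprocity gives a non-zero map $V\to\Ind^G_P(V_N)$, which is injective because $V$ is irreducible.

\vskip4pt
b) Non-zero Hausdorff quotients of $V_N$ are admissible and cuspidal, and $V$ embeds into their inductions. So it suffices to find a minimal non-zero closed $L$-stable subspace of $E$. For any closed $L$-stable $X\sub E$, Theorem \ref{main} identifies $X_n$ with the closure of the image of $X$ in $\cV_n$.

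\vskip4pt
1) We first show, following \cite{DS}, that $Z(\frg)$ acts on $\cV$ through a finite-dimensional quotient. Fix $m$ with $\cV_m\neq 0$, and take a simple $\hU_m(\frg)$-quotient of $\cV_m$. Its annihilator $\frm\sub Z(\frg)$ has finite codimension by Theorem \ref{review} c). The subspace $\frm\cV$ is closed, $G$-stable and proper, so it is zero.

Hence $Z(\frl)$ acts on $E$ through a finite-dimensional quotient. Choose an irreducible polynomial $\psi\in K[t]$ such that $E^\psi=\ker(\psi(h)|E)$ is non-zero. This space is closed and $L$-stable. Let $\mathcal S$ be the set of its non-zero closed $L$-stable subspaces.

\vskip4pt
2) There is $n_0$ such that $X_{n_0}\neq 0$ for all $X\in\mathcal S$. Indeed, write $G=\bigcup_iHg_iP$ with finitely many $g_i$. As $V$ is irreducible, the sets $Hg_iX$ span a dense subspace of $\cV$. So some $g_iX$ has non-zero image in $\cV_m$. By continuity there is $n_0$ such that each $g_i$ maps the kernel of $\cV\to\cV_{n_0}$ into the kernel of $\cV\to\cV_m$. This $n_0$ has the required property.

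\vskip4pt
3) For each $n$, the spaces $X_n$ with $X\in\mathcal S$ satisfy the descending chain condition. If ${\bf L}$ is a torus, then $U(\frl)=Z(\frl)$, and $E_n$ is finite-dimensional by 1). Otherwise consider the highest weight module $M=\hU_n(\frg)X_n\sub\cV_n$. We have $M=X_n+\Fil^1M$, and $\psi(h+j)$ kills $\gr^jM$. For $j\geq 1$ the polynomials $\psi(t)$ and $\psi(t+j)$ are coprime. By Proposition \ref{separated}, $\psi(h)$ is therefore injective on $\Fil^1M$. Thus $X_n=\ker(\psi(h)|M)$ is determined by $M$. The claim follows because $\cV_n$ has finite length.

\vskip4pt
4) Let $(X^i)$ be a chain in $\mathcal S$. By 3), for each $n$ there is a smallest space $S_n$ among the $X^i_n$. For given $n$, a single $X^i$ realizes both $S_n$ and $S_{n+1}$. So the $S_n$ define a coadmissible module, and this module is $\bigcap_iX^i$. It is non-zero, since $S_{n_0}\neq 0$ by 2). By Zorn's lemma, $\mathcal S$ has a minimal element.
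\end{proof}

\end{document}
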